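\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\hq}{/\!/}
\newcommand{\cov}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
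\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(}\theenumi\textup{)}}

\title[The Sullivan conjecture for $h$-cobordism spaces]{On the Sullivan conjecture for $h$-cobordism spaces and diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the analogue of the Sullivan conjecture fails for the $h$-cobordism space of every compact manifold of dimension at least $5$, and for the diffeomorphism group of every orientable or even-dimensional compact manifold of dimension at least $6$. In particular, these spaces are never finite-dimensional up to homotopy. In dimensions at least $8$, we identify embedding calculus with the localization which corrects this failure.
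\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The $h$-cobordism space $\cH(M)$ of a compact smooth manifold classifies bundles of $h$-cobordisms on $M$. Its base component is the classifying space of the concordance group $C(M)$. After stabilization in the dimension, $\cH(M)$ becomes an infinite loop space which is described by algebraic $K$-theory \cite{WJR}, and Raptis and Steimle \cite{RS} showed that it can then be recovered from the category of $h$-cobordisms. For a fixed manifold, these descriptions apply in a range of degrees bounded in terms of the dimension \cite{Ig}. In this paper, we study a property of $\cH(M)$, and of the diffeomorphism group $\Diff_\partial(M)$, which depends on all degrees at once.

Let $C_p$ be the cyclic group of prime order $p$. A space $Y$ is called \emph{null} (at $p$) if $Y\to\Map(BC_p,Y)$ is a weak equivalence. By Miller's solution of the Sullivan conjecture \cite{Mi}, finite-dimensional complexes are null. Infinite loop spaces lie at the other extreme: a simply connected one has no essential map to a $p$-complete null space \cite{McG}. So one may ask whether $C(M)$ and $\Diff_\partial(M)$ behave like Lie groups or like algebraic $K$-theory. We show that they are composed of one part of each kind.

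\medskip

The null part of a simply connected space $X$ is its \emph{Neisendorfer localization} $L_pX$, the universal $p$-complete null space under $X$ \cite{Ne}. We write $X\cov n$ for the $n$-connected cover, $T_\infty$ for the limit of the embedding calculus tower (see Section \ref{sec:calculus}), and $\Aut(E_d)$ for the derived automorphisms of the little $d$-discs operad. Throughout, $M$ is a non-empty compact connected smooth $d$-manifold, possibly with boundary.

\begin{thm}\label{thm:local}
Let $d\geq 8$, and let $X\to Y$ be one of the maps
\[C(M)\to T_\infty C(M),\qquad \Diff_\partial(M)\to T_\infty\Diff_\partial(M),\qquad \Top(d)\to\Aut(E_d).\]
Then $Y$ is null at every prime $p$, and for every $n\geq 2$ the induced map
\[L_p(X\cov n)\longrightarrow (Y\cov 1)^\wedge_p\]
is an isomorphism on $\pi_i$ for all $i\geq 3$.
\end{thm}

Thus the $p$-adic limit of embedding calculus can be recovered from any highly connected cover of the group, by a construction which makes no reference to manifolds. Our next two results show that the remaining part is non-trivial. Recall that $p$ is \emph{irregular} if it divides the class number of $\ZZ[\zeta_p]$; the smallest example is $37$.

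\begin{thm}\label{thm:K}
Let $p$ be an irregular prime.
\begin{enumerate}
\item If $d\geq 5$, there are non-trivial bundles of $h$-cobordisms on $M$ over $\Sigma^jBC_p$ for infinitely many $j$.
\item If $d\geq 6$ is even, there are non-trivial smooth $M$-bundles over $\Sigma^jBC_p$ for infinitely many $j$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:L}
Let $M$ be orientable, $d\geq 6$, and let $p$ be any odd prime. For every $j\geq 0$ with $j+d$ odd, there are uncountably many pairwise non-isomorphic smooth $M$-bundles over $\Sigma^jBC_p$.
\end{thm}

Here $M$-bundles are trivialized along $\partial M$. A closed manifold has only countably many smooth $C_p$-actions up to conjugacy \cite{Pa}. So for $M$ closed, $d$ odd and $j=0$, all but countably many of the bundles in Theorem \ref{thm:L} are not induced by an action. Bundles over $BSU(2)$ which are not induced by an action were found for particular fibers by Reinhold \cite{Re}.

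\begin{cor}\label{cor:main}
Let $X=C(M)$ with $d\geq 5$, or let $X=\Diff_\partial(M)$, where $d\geq 6$ and $M$ is orientable or of even dimension.
\begin{enumerate}
\item Neither the identity component of $X$, nor that of any iterated loop space of $X$, is dominated by a finite-dimensional complex.
\item For every irregular prime $p$, the map $X\to T_\infty X$ fails to be an isomorphism on mod $p$ homotopy groups in infinitely many degrees.
\end{enumerate}
\end{cor}

Part (i) addresses a problem which goes back to Antonelli, Burghelea and Kahn \cite{ABK}, who proved that the identity component of the diffeomorphism group does not have the homotopy type of a finite complex for spheres of dimension at least $7$ and for certain other manifolds. For discs of dimension at least $6$, the statement about diffeomorphisms also follows from the rational classes of Krannich and Kupers \cite{KK2}. Rational classes do not decide nullity, however: $\Omega(S^3\vee S^3)$ is null. Regarding (ii), the non-convergence of embedding calculus for diffeomorphisms was proved for spin manifolds in \cite{KK1}, without control over mod $p$ homotopy. The statements about $C(M)$ carry over to the $h$-cobordism category of \cite{RS} when $M$ has no handles of codimension less than $3$ (Corollary \ref{cor:cat}).

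\medskip

The proofs are organized as follows. Theorem \ref{thm:local} is a short deduction, given in Sections \ref{sec:null} and \ref{sec:calculus}, from the theorems of Miller and McGibbon and from the theorem of Krannich and Kupers \cite{KK1} that the Disc-structure space is an infinite loop space. Most of the work goes into Theorems \ref{thm:K} and \ref{thm:L}. In Section \ref{sec:twist}, we show that the monodromy of a family of punctured $6$-manifolds can be changed, $p$-adically, into any local system with the same profinite completion. In Section \ref{sec:bundles}, we make this change using an ideal class of $\ZZ[\zeta_p]$, or the $E_8$-lattice. The obstruction to filling in the puncture then produces disc bundles, which remain non-trivial in $M$ by an index theorem.

The use of the obstruction at the puncture is due to Weiss \cite{We} and Kupers \cite{Ku}. Our $p$-completion of configuration spaces is analogous to their rationalization in \cite{KK2}. Residual finiteness in embedding calculus was established by Mezher \cite{Me} and applied to exotic spheres in \cite{KKM}. The cyclotomic classes which we use appear in the work of Feng, Galatius and Venkatesh \cite{FGV}.

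We do not classify the bundles over $\Sigma^jBC_p$. Our method also leaves open the case of diffeomorphisms of non-orientable manifolds of odd dimension, and of manifolds of dimension $4$ and $5$.

\section{Null spaces and negligible spaces}\label{sec:null}

In this section, we fix a prime $p$ and collect the homotopy theory that we need. We write $[-,-]$ for pointed homotopy classes. Null spaces are closed under homotopy limits and retracts, and under passing to covering spaces and to unions of components. The total space of a fibration with null base and null fibers is null.

We call a space \emph{local} if it is null and $H\FF_p$-local. A map is an \emph{$L_p$-equivalence} if it induces a weak equivalence on mapping spaces into every local space, and $Z$ is \emph{acyclic} if $Z\to *$ is an $L_p$-equivalence. A map with acyclic homotopy fibers is an $L_p$-equivalence, because its source is the homotopy colimit of these fibers over its target.

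\begin{thm}[Miller, McGibbon]\label{thm:MM}\
\begin{enumerate}
\item Every finite-dimensional CW complex is null \cite[Theorem A]{Mi}.
\item If $B$ is connected with $\widetilde H_*(B;\ZZ[\frac1p])=0$ and $Y$ is nilpotent, then $\Map_*(B,Y)\to\Map_*(B,Y^\wedge_p)$ is a weak equivalence \cite[Theorem 1.5]{Mi}.
\item A connected infinite loop space with torsion fundamental group is acyclic \cite{McG}.
\end{enumerate}
\end{thm}

For simply connected $X$, we define $L_pX$ as the $p$-completion of the $BC_p$-nullification of $X$. It is local by (ii), and $X\to L_pX$ is an $L_p$-equivalence.

\begin{lem}\label{lem:torsion}
Let $B$ be a connected infinite loop space whose homotopy groups are finite $p$-groups, and let $Y$ be a null loop space. Then $[B,Y]=*$.
\end{lem}
\begin{proof}
Replace $Y$ by its base component. By (ii), $Y^\wedge_p$ is local and $[B,Y]=[B,Y^\wedge_p]$. Now apply (iii).
\end{proof}

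\begin{defn}
A pointed space $Z$ is \emph{negligible} if $Z\cov2$ is acyclic.
\end{defn}

\begin{lem}\label{lem:negligible}\
\begin{enumerate}
\item If $Z\cov n$ is acyclic for one $n\geq 2$, then it is acyclic for all $n\geq 1$.
\item If the fiber and the base of a homotopy fiber sequence are negligible, so is the total space.
\item If the base component of $\Omega^kZ$ is an infinite loop space for some $k\geq0$, then $Z$ is negligible.
\end{enumerate}
\end{lem}
\begin{proof}
The spaces $K(A,n)$ are acyclic for $n\geq 2$ by Theorem \ref{thm:MM}(iii). Hence $Z\cov{n+1}\to Z\cov n$ is an $L_p$-equivalence for $n\geq 2$. Together with the fiber sequence $Z\cov2\to Z\cov1\to K(\pi_2Z,2)$, this proves (i).

Given a fiber sequence $Z'\to Z\to Z''$, the homotopy fiber of $Z\cov2\to Z''\cov2$ is simply connected and has the same $3$-connected cover as $Z'$. So it is acyclic by (i), and (ii) follows.

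Infinite loop spaces are negligible. If $\Omega Z$ is negligible, then $*\to Z\cov3$ has acyclic homotopy fiber, so $Z$ is negligible. This proves (iii).
\end{proof}

\begin{prop}\label{prop:recognition}
Let $X\to Y$ be a pointed map with null target and negligible homotopy fiber, and let $n\geq2$. Then $L_p(X\cov n)\to(Y\cov1)^\wedge_p$ is an isomorphism on $\pi_i$ for $i\geq3$.
\end{prop}
\begin{proof}
The homotopy fiber of $X\cov n\to Y\cov2$ is simply connected and negligible, so this map is an $L_p$-equivalence. Let $A=\pi_2Y$, let $A'\subset A$ be the subgroup of $p$-power torsion, and let $Y'$ be the homotopy fiber of $Y\cov1\to K(A/A',2)$. Then $Y'$ is simply connected, and it is null because $Y\cov1$ and $K(A/A',1)$ are null. The map $Y\cov2\to Y'$ has the acyclic homotopy fiber $K(A',1)$. Therefore $L_p(X\cov n)\simeq (Y')^\wedge_p$. Since $A/A'$ has no $p$-torsion, the only homotopy group of $K(A/A',2)^\wedge_p$ is in degree $2$, and the claim follows.
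\end{proof}

\section{Embedding calculus as a localization}\label{sec:calculus}

In this section, we prove Theorem \ref{thm:local}. Let $V$ and $N$ be $d$-manifolds with a common boundary. Consider the poset of open subsets $O\subset V$ which are the disjoint union of an open collar of $\partial V$ and finitely many open discs, and set
\[T_\infty\Emb_\partial(V,N)=\holim_O\Emb_\partial(O,N).\]
Equivalently, this is the space of maps between the presheaves which $V$ and $N$ represent on the $\infty$-category of such unions of a collar and discs \cite{BW1}. The map $\Emb_\partial(V,N)\to T_\infty\Emb_\partial(V,N)$ is a weak equivalence if $V$ is obtained from a collar by attaching handles of index at most $d-3$ \cite{GW,GK}. We write
\[T_\infty\Diff_\partial(M)=T_\infty\Emb_\partial(M,M),\qquad T_\infty C(M)=\holim_O CE(O,M),\]
where $CE(O,M)$ is the space of concordance embeddings $O\times I\to M\times I$.

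\begin{lem}\label{lem:null}
The spaces $T_\infty\Emb_\partial(V,N)$ and $\Aut(E_d)$ are null at every prime. The same holds for $T_\infty C(M)$ if $d\geq3$.
\end{lem}
\begin{proof}
The space $\Emb_\partial(O,N)$ is equivalent to a space of framed configurations in $N$. This is a manifold, so it is null, and hence so is the homotopy limit. The derived endomorphism space of $E_d$ is a mapping space of dendroidal spaces \cite{BW2}, and therefore a homotopy limit of products of configuration spaces of $\RR^d$.

Finally, the restriction $CE(O,M)\to\Emb_\partial(O,M)$ has null base. Its homotopy fibers are spaces of embeddings of $1$-handles in $M\times I$. These are null, because embedding calculus converges for them.
\end{proof}

\begin{lem}\label{lem:conc}
For $d\geq3$, the homotopy fiber sequence $\Diff_\partial(M\times I)\to C(M)\to\Diff_\partial(M)$ maps to a homotopy fiber sequence
\[T_\infty\Diff_\partial(M\times I)\to T_\infty C(M)\to T_\infty\Diff_\partial(M).\]
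\end{lem}
\begin{proof}
Let $O^+$ be the union of $O\times I$ with a fixed open collar of $M\times\partial I$. The homotopy fiber of $CE(O,M)\to\Emb_\partial(O,M)$ over the inclusion is, naturally in $O$,
\[\Emb_\partial(O^+,M\times I)\simeq T_\infty\Emb_\partial(O^+,M\times I).\]
For each finite subset of the interior of $M\times I$, the poset of those $O$ for which $O^+$ contains it is non-empty and directed downwards. By \cite[Theorem A.3.1]{Lu}, applied to configuration spaces, the presheaf represented by $M\times I$ is thus the homotopy colimit of those represented by the $O^+$. So the homotopy limit of these fibers is $T_\infty\Diff_\partial(M\times I)$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:local}.}
By Lemma \ref{lem:null} and Proposition \ref{prop:recognition}, it suffices to show that the three homotopy fibers are negligible. The homotopy fiber of $\Diff_\partial(M)\to T_\infty\Diff_\partial(M)$ is the loop space of the Disc-structure space $S^{\mathrm{Disc}}_\partial(M)$, which is an infinite loop space for $d\geq8$ by \cite[Theorem B]{KK1}. So this fiber is negligible. The case of $C(M)$ follows from this and Lemmas \ref{lem:conc} and \ref{lem:negligible}(ii). Lastly, the base components of $\Omega^{d+1}(\Aut(E_d)/\Top(d))$ and $S^{\mathrm{Disc}}_\partial(D^d)$ are equivalent \cite{BW2}, \cite[Section 8]{KK1}, and Lemma \ref{lem:negligible}(iii) applies. \qed

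\medskip

We record the consequence for the $h$-cobordism category $\mathcal C^\sim$ of \cite{RS}. The comparison map constructed there is an equivalence only in a range of degrees, but over suspensions of $BC_p$ there is no such restriction.

\begin{cor}\label{cor:cat}
Let $d\geq6$, and suppose that $M$ has handle dimension at most $d-3$. Then $\Omega_MB\mathcal C^\sim\to\cH(M)$ induces a bijection on $[\Sigma^jBC_p,-]$ for all primes $p$ and all $j\geq1$.
\end{cor}
\begin{proof}
By \cite[Theorem 1.1]{RS}, the homotopy fiber over the trivial $h$-cobordism is a union of components of the space of embeddings of $M$ into its interior. This is null by convergence and Lemma \ref{lem:null}.
\end{proof}

\section{Changing the monodromy of a family}\label{sec:twist}

In this section, we study families of framed $6$-manifolds with a puncture. The main result (Proposition \ref{prop:twist}) allows us to change their monodromy. We then construct the families to which it will be applied.

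Let $W_g=\#^g(S^3\times S^3)$ with $g\geq2$. Fix a disc $D^6\subset W_g$ and a point $*\in\partial D^6$. Let $W_{g,1}$ be the complement of the open disc, and $U=W_{g,1}-\{*\}$. Let $\cG$ be the group of those diffeomorphisms of $W_g-\{*\}$ which fix $D^6-\{*\}$ pointwise and are isotopic to an element of $\Diff_\partial(W_{g,1})$. We give it the weak $C^\infty$-topology. One-point compactification defines a continuous homomorphism $\cG\to\Homeo(W_g)$.

The map $\cG\to\Emb_\partial(U,U)$ is an equivalence onto a union of components. Indeed, $U$ is the union of a compact handlebody and an end $D^5\times[0,\infty)$. Restriction of embeddings to the handlebody is an equivalence. Restriction of diffeomorphisms is a fibration, whose fiber consists of diffeomorphisms of the end relative to its boundary. This fiber is contracted by rescaling the last coordinate.

Fix any framing $\ell$ of $U$. Let $\mathrm{Fr}(U)$ be the space of framings which agree with $\ell$ on $\partial U$, and let
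\[\cB\subset \mathrm{Fr}(U)\hq\cG\]
be the component of $\ell$ in the homotopy orbit space. We put $\Gamma=\pi_1\cB$.

\begin{lem}\label{lem:pi1}
The action on $H_3(U)$ identifies $\Gamma$ with a subgroup of finite index in $\Sp_{2g}(\ZZ)$.
\end{lem}
\begin{proof}
We have $\mathrm{Fr}(U)\simeq\Map_*(\bigvee^{2g}S^3,SO(6))$, and $\pi_4SO(6)=0$. So $\Gamma$ is the stabilizer of $[\ell]\in\pi_0\mathrm{Fr}(U)$ in $\pi_0\cG$.

By \cite{Kr}, the group $\pi_0\Diff_\partial(W_{g,1})$ surjects onto $\Sp_{2g}(\ZZ)$. The kernel, modulo the diffeomorphisms supported in a disc, is isomorphic to $\Hom(H_3(U),\pi_3SO(3))$. This isomorphism records the change in the normal framings of embedded spheres.

Diffeomorphisms supported in a disc become trivial in $\pi_0\cG$, because the disc can be moved to infinity. The group $\Hom(H_3(U),\pi_3SO(3))$ acts on $\pi_0\mathrm{Fr}(U)\cong\Hom(H_3(U),\pi_3SO(6))$ by translation. Since $\pi_3SO(3)\to\pi_3SO(6)$ is injective with image of index $2$, this action is free and has finitely many orbits. The lemma follows.
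\end{proof}

By a \emph{symplectic lattice} we mean a finitely generated free abelian group with a unimodular skew-symmetric form. A map $X\to\cB$ has a \emph{monodromy}, which is a local system of symplectic lattices on $X$.

\begin{prop}\label{prop:twist}
For each prime $p$, there is a map $\cB\to\cB_p$ which is an isomorphism on $\pi_1$ and on $\FF_p$-homology and has the following property. Let $X$ be connected, let $f\colon X\to\cB$ have monodromy $L$, and let $L'$ be a local system of symplectic lattices on $X$ with an isometry $L'\otimes\widehat\ZZ\cong L\otimes\widehat\ZZ$. Then there is a map $f'\colon X\to\cB_p$ with monodromy $L'$.
\end{prop}
\begin{proof}
\emph{Step 1: presheaves.} Let $\mathcal M$ be the $\infty$-category of framed $6$-manifolds with boundary $(\partial U,\ell)$. A morphism is an embedding together with a path between the two framings of its source, both relative to the boundary. Let $\mathcal D$ be the full subcategory of disjoint unions of an open collar and finitely many copies of $\RR^6$. Let $\mathcal D_k\subset \mathcal D$ be the part with at most $k$ copies.

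Let $\cE$ be the presheaf on $\mathcal D$ represented by $U$. Its values are equivalent to ordered configuration spaces of the interior of $U$, so they are simply connected and of finite type. We write $\Map_k$ for mapping spaces of presheaves restricted to $\mathcal D_k$. As $U$ has only $3$-handles, the map $\mathcal M(U,U)\to\Map_k(\cE,\cE)$ is $(k-2)$-connected by \cite[Corollary 2.5]{GW} and \cite{BW1}. The framings do not affect this estimate, because they form a homotopy sheaf. In particular, $\cB\to B\Aut(\cE)$ is an isomorphism on $\pi_i$ for $i\geq2$.

The restriction of $\cE$ to $\mathcal D_k$ is built from representables by finitely many homotopy pushouts. To see this, choose $k+1$ parallel cocores of a handle of maximal index. A configuration of at most $k$ points misses one of them. So the presheaf is the homotopy colimit of the punctured cube of presheaves obtained by removing non-empty sets of these cocores. Each manifold in that cube has fewer handles of maximal index. By induction we arrive at unions of discs, and the same argument reduces their number to at most $k$.

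\emph{Step 2: higher homotopy groups.} Let $\widehat\cE$ be the objectwise $p$-completion of $\cE$. Completion is a functor, so it induces a map of monoids
\[\End(\cE)\to\End(\widehat\cE)\simeq\Map(\cE,\widehat\cE).\]
The components of a homotopy pullback of nilpotent spaces of finite type are nilpotent of finite type, and their formation commutes with $p$-completion \cite[Sections 4.4 and 11.2]{MP}. By Step 1, the identity component of $\Map_k(\cE,\cE)$ is therefore of finite type, and the corresponding component of $\Map_k(\cE,\widehat\cE)$ is its $p$-completion. Each of their homotopy groups is eventually constant in $k$. Passing to the limit, we find for $i\geq2$ that $\pi_i\cB$ is finitely generated and that
\begin{equation}\label{eq:completion}
\pi_iB\Aut(\widehat\cE)\cong\pi_i\cB\otimes\ZZ_p.
\end{equation}

\emph{Step 3: the group $\Pi=\pi_0\Aut(\widehat\cE)$ is profinite.} Let $Q_s$ be the $s$-th stage of the Bousfield--Kan $\FF_p$-completion tower \cite{BK}, followed by the $s$-th Postnikov truncation. Let $q_s\colon\mathrm{id}\to Q_s$ be the natural map. Then $\widehat\cE\simeq\holim_sQ_s\widehat\cE$. The values of $Q_s\widehat\cE$ are $H\FF_p$-local and have finite total homotopy. By Step 1, the space
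\[\Map_s(\widehat\cE,Q_s\widehat\cE)\simeq\Map_s(\cE,Q_s\widehat\cE)\]
has finitely many components and finite homotopy groups. Hence $\pi_0\End(\widehat\cE)$ is the inverse limit of the finite sets $\pi_0\Map_s(\widehat\cE,Q_s\widehat\cE)$.

Write $a\sim_s a'$ if $q_sa\simeq q_sa'$ on $\mathcal D_s$. If $a\sim_sa'$ and $b\sim_sb'$, then
\[q_sab\simeq q_sa'b\simeq Q_s(a')q_sb\simeq Q_s(a')q_sb'\simeq q_sa'b'.\]
So $\sim_s$ is a congruence, and $\pi_0\End(\widehat\cE)$ is an inverse limit of finite monoids. Its group of units $\Pi$ is thus an inverse limit of finite groups. Consequently, $\Gamma\to\Pi$ extends over the profinite completion $\widehat\Gamma$.

\emph{Step 4: conclusion.} Define $\cB_p$ as the homotopy pullback $B\Gamma\times_{B\Pi}B\Aut(\widehat\cE)$. The map $\cB\to\cB_p$ is an isomorphism on $\pi_1$. By \eqref{eq:completion}, it is a $p$-completion on universal covers, and hence an isomorphism on $\FF_p$-homology.

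Let $\rho\colon\pi_1X\to\Gamma$ be induced by $f$. In a symplectic basis, $L'$ is given by $\rho'=v\rho v^{-1}$ for some $v\in\Sp_{2g}(\widehat\ZZ)$. By the congruence subgroup property and strong approximation, $\Sp_{2g}(\widehat\ZZ)$ is the profinite completion of $\Sp_{2g}(\ZZ)$ \cite{BMS}. It therefore contains $\widehat\Gamma$ as an open subgroup, by Lemma \ref{lem:pi1}. After changing the basis, we may assume that $v\in\widehat\Gamma$. Then $\rho'$ takes values in $\widehat\Gamma\cap\Sp_{2g}(\ZZ)=\Gamma$, and by Step 3 it becomes conjugate to $\rho$ in $\Pi$. So the map $X\to B\Gamma$ given by $\rho'$ and the map $X\to B\Aut(\widehat\cE)$ given by $f$ are freely homotopic in $B\Pi$. Together they define $f'$.
\end{proof}

The next proposition is a version of the decoupling argument of B\"odigheimer and Tillmann \cite{BT}. Let $H=H_3(W_{1,1})$ be the standard symplectic plane.

\begin{prop}\label{prop:permutation}
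Let $F$ be a finite group, $S$ a finite $F$-set, and $a\colon K\to BF$ a map from a finite connected complex. For suitable $g$ and $\ell$, there are a connected space $X$ and maps
\[f\colon X\to\cB,\qquad b\colon X\to BF,\qquad s\colon\Sigma K\to\Sigma X\]
such that $\Sigma b\circ s\simeq\Sigma a$, and such that the monodromy of $f$ has $b^*(\ZZ[S]\otimes H)$ as an orthogonal summand.
\end{prop}
\begin{proof}
Write $W_{h+|S|,1}=N_h\cup(S\times W_{1,1})$, where $N_h$ is the complement of $|S|$ discs in $W_{h,1}$. Choose a framing which is the same on all copies of $W_{1,1}$. Let $\cN_h$ and $\cN_h'$ be the moduli spaces of $2$-connected framed $6$-manifolds with the framed boundaries of $N_h$ and $W_{h+|S|,1}$, respectively. We increase $h$ by gluing copies of $S^3\times S^3$ to the outer boundary sphere, with admissible framings in the sense of \cite{GRW}.

Gluing in $S\times W_{1,1}$ defines maps $\cN_h\to\cN'_h$. The pair $(W_{1,1},\partial W_{1,1})$ is $2$-connected. By \cite[Theorem 1.2]{GRW}, the induced map of homotopy colimits $\cN_\infty\to\cN'_\infty$ is therefore a homology isomorphism.

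The group $F$ acts on $\cN_h$ by permuting the inner boundary spheres. This commutes with stabilization, and the gluing map factors through $\cN_h\hq F$. By comparison of Serre spectral sequences over $BF$, the map
\[\cN_\infty\hq F\longrightarrow BF\times\cN_\infty'\]
is a homology isomorphism. On each component it becomes a weak equivalence after one suspension.

Let $X_h\subset\cN_h\hq F$ be the component of $N_h$. Since $K$ is finite, $\Sigma a$ lifts to $\Sigma X_h$ for some large $h$, and we put $X=X_h$. The glued family over $X$ is a bundle of framed manifolds $W_{h+|S|,1}$. It defines $f$, and the inserted copies of $W_{1,1}$ provide the required summand.
\end{proof}

\section{Bundles over classifying spaces}\label{sec:bundles}

\subsection{\normalfont\textit{Outline}}
From now on, $p$ is odd. We write $G/\Top(a)$ for the homotopy fiber of $B\Top(a)\to BG$. It classifies $\RR^a$-bundles with a stable fiber homotopy trivialization. Smoothing theory turns a map into $\Omega^{a+1}(G/\Top(a))$ into a smooth $D^a$-bundle.

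In subsection \ref{sub:lift}, we construct a map $\cB\to\Omega^6(G/\Top(6))$ and express two of its invariants in terms of the monodromy. The results of Section \ref{sec:twist} then realize prescribed values of these invariants over $BF$. In subsection \ref{sub:arith}, we let $F$ grow and obtain maps out of infinite loop spaces. In subsection \ref{sub:implant}, we insert the resulting disc bundles into a given manifold.

\subsection{\normalfont\textit{Characteristic classes}}\label{sub:lift}
A \emph{characteristic class} of rank $a$, with values in a spectrum $R$, is a map $u$ to $R$ from the Thom spectrum of the negative of the universal $\RR^a$-bundle, or of its oriented version. So it assigns a map $u(\xi)\colon X^{-\xi}\to R$ to a bundle $\xi$ over $X$. Let $E\to Y$ be a bundle of closed topological $a$-manifolds with vertical tangent bundle $\tau$. We denote by $\int_Eu\in R^0(Y)$ the composite of $u(\tau)$ with the Pontryagin--Thom map $\Sigma^\infty_+Y\to E^{-\tau}$.

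Over $G/\Top(a)$, the given trivialization turns $u$ into a map to $\Omega^\infty(S^a\wedge R)$. Subtracting the value at the base point and looping, we obtain
\[\epsilon_u\colon\Omega^a(G/\Top(a))\longrightarrow\Omega^\infty R.\]
If $P$ is a closed smooth manifold and $u$ has rank $a+\dim P$, then $u_P(\xi)=\int_Pu(\xi\oplus TP)$ is a characteristic class of rank $a$, and $\int_Eu_P=\int_{E\times P}u$.

We use two characteristic classes, and we quote the following facts about them.

\smallskip

\emph{The Euler class} $e$, with $R=K(\ZZ)$, is the linearization of the $A$-theory Euler class of Dwyer, Weiss and Williams \cite{DWW}. On vector bundles it lifts along the unit $\mathbb S\to K(\ZZ)$. By their index theorem for topological bundles, $\int_Ee$ is the fiberwise Euler characteristic, which is a fiber homotopy invariant. If the fibers have free homology, it is the alternating sum of the classes of the homology local systems \cite[Section 6]{DWW}.

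\smallskip

\emph{The Sullivan orientation} $\Delta$, with $R=\Sigma^{-a}KO[\frac12]$, is defined for oriented bundles. Up to sign, $\epsilon_\Delta$ is obtained by looping the stabilization followed by Sullivan's equivalence $G/\Top[\frac12]\simeq BO[\frac12]$ \cite[Chapters 4 and 5]{MM}. The family signature theorem \cite[Section 3]{RW} computes $\int_E\Delta$ up to phantom maps. It vanishes for odd $a$, and for even $a$ it depends only on the local system $L$ of middle homology with its intersection form. For $a=6$ it equals $\pm\sigma(L^+)$. Here $L^+$ is $L\otimes\RR$ with a compatible complex structure, and
\[\sigma\colon K^0(Y)\to KO[\tfrac12]^{-6}(Y),\qquad \sigma(\eta)=\tfrac12\, r\bigl(\mathsf b^3\,\psi^2(\bar\eta-\eta)\bigr),\]
where $\mathsf b$ is the Bott class and $r$ is realification. Note that $\sigma$ is additive, that $\sigma(\bar\eta)=-\sigma(\eta)$, and that $\sigma$ is an isomorphism on $\widetilde K^0(S^{4i+2})[\frac12]$.

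\smallskip

We also need the uniqueness of the Spivak fibration in families.

\begin{lem}\label{lem:spivak}
Let $c\colon E\to E'$ be a fiberwise map of degree one between bundles of closed $a$-manifolds, covered by a bundle map $\tau\to\xi$. Then there is a stable fiber homotopy equivalence $t$ from $\xi$ to the vertical tangent bundle $\tau'$ of $E'$ such that
\[\textstyle\int_Eu=\int_{E'}t_*u(\xi)\]
for every characteristic class $u$. Over an open set above which $c$ and its bundle map are the identity, $t$ is the identity.
\end{lem}
\begin{proof}
Over $y\in Y$, the Pontryagin--Thom map of $E_y$ and the map $c$ give a map $\mathbb S\to(E'_y)^{-\xi}$. By Atiyah duality, these maps form a section of the parametrized sphere spectrum $S^{\tau'-\xi}$ over $E'$. At each point, the degree of this section is that of $c$, so it is an equivalence $t$. By construction, $t$ carries our map to the Pontryagin--Thom map of $E'$. The construction is local in $E'$.
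\end{proof}

Let $E\to\cB$ be the topological $W_g$-bundle obtained by one-point compactification, and let $L$ be its monodromy. It contains $\cB\times D^6$. On the closure $E_0$ of the complement, $\tau$ is trivialized by the framing, since $U\subset W_{g,1}$ is a homotopy equivalence. Choose a fiberwise map $c\colon E\to\cB\times S^6$ which is the identity on $D^6$ and maps $E_0$ to the opposite hemisphere. Then $\tau\cong c^*\xi$, where $\xi$ is clutched from the two trivializations of $\tau$ over $\cB\times\partial D^6$.

Lemma \ref{lem:spivak} and the stable framing of $S^6$ give a stable fiber homotopy trivialization of $\xi$. These data are constant over $\cB\times D^6$, so they define a map
\[\kappa\colon\cB\longrightarrow\Omega^6(G/\Top(6)).\]
By the lemma, $\epsilon_u\kappa$ agrees with $\int_Eu$ up to a sign and a constant.

Now let $u=\Delta$, or let $u=e_{S^m}$ with $m\geq0$ even. We set
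\[\Xi=\bigl(\Omega^6_0(G/\Top(6))\bigr)^\wedge_p,\qquad\Lambda=(\Omega_0^\infty R)^\wedge_p,\]
and regard $\kappa$, after translation, as a map to $\Xi$. The two index theorems give
\begin{equation}\label{eq:index}
\epsilon_u\kappa=\pm\phi(L)\in[\cB,\Lambda],\qquad
\phi(L)=\begin{cases}\sigma(L^+)&\text{if }u=\Delta,\\ 2([L]-\operatorname{rank}L)&\text{if }u=e_{S^m}.\end{cases}
\end{equation}

The homotopy groups of $B\Top(6)$ are finitely generated \cite{Ku}. Hence $\Xi$ and $\Lambda$ are iterated loop spaces whose homotopy groups are finitely generated $\ZZ_p$-modules. For a connected CW complex $Y$, the groups $[Y,\Xi]$ and $[Y,\Lambda]$ are thus compact $\ZZ_p$-modules, and they are the inverse limits of their values on finite subcomplexes. In particular, there are no phantom maps in \eqref{eq:index}. By compactness, a class in $[Y,\Lambda]$ lifts to $\Xi$ as soon as it does so on each finite subcomplex.

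\begin{prop}\label{prop:lift}
Let $F$ be a finite group, $S$ a finite $F$-set, and $V_0=\ZZ[S]\otimes H$. Let $V$ be a symplectic $F$-lattice with an equivariant isometry $V\otimes\widehat\ZZ\cong V_0\otimes\widehat\ZZ$. Then $\phi(V)-\phi(V_0)\in[BF,\Lambda]$ lifts along $\epsilon_u\colon\Xi\to\Lambda$.
\end{prop}
\begin{proof}
It suffices to find a lift over a finite subcomplex $a\colon K\subset BF$. Take $X$, $f$, $b$ and $s$ as in Proposition \ref{prop:permutation}, and write the monodromy of $f$ as $L_0\oplus b^*V_0$. Proposition \ref{prop:twist} provides $f'\colon X\to\cB_p$ with monodromy $L_0\oplus b^*V$.

The spaces $\Xi$ and $\Lambda$ are $H\FF_p$-local. So $\kappa$ extends over $\cB_p$, and \eqref{eq:index} continues to hold there. As $\phi$ is additive,
\[\epsilon_u(\kappa f'-\kappa f)=\pm b^*\bigl(\phi(V)-\phi(V_0)\bigr).\]
Since $\epsilon_u$ is a loop map, $s$ induces compatible maps $[X,\Xi]\to[K,\Xi]$ and $[X,\Lambda]\to[K,\Lambda]$. These satisfy $s^*b^*=a^*$. So $\pm s^*(\kappa f'-\kappa f)$ is the desired lift.
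\end{proof}

\subsection{\normalfont\textit{Two choices of lattices}}\label{sub:arith}
The first choice is based on the $E_8$-lattice. A rational counterpart of the following statement is proved in \cite{KK2}.

\begin{prop}\label{prop:signature}
The map $\epsilon_\Delta\colon\Xi\to\Lambda$ has a section up to homotopy.
\end{prop}
\begin{proof}
We first show that $\sigma(\eta)\in[BF,\Lambda]$ lifts to $\Xi$ for every virtual complex representation $\eta$ of a finite group $F$. By a theorem of Wall, $L_2(\ZZ F)\to L_2(\RR F)$ is an isomorphism after inverting $2$ (see \cite[Section 2]{HT}). So there is a symplectic $F$-lattice $V_1$, free over $\ZZ F$, with multisignature
\[V_1^+-\overline{V_1^+}=2^k(\eta-\bar\eta)\]
for some $k$. Then $\phi(V_1)=2^k\sigma(\eta)$.

Let $H_+$ be the symmetric hyperbolic plane, and put $V=V_1\otimes E_8$ and $V_0=V_1\otimes H_+^{\oplus4}$. The lattice $V_0$ is hyperbolic on a free $\ZZ F$-module, so it has the form $\ZZ[S]\otimes H$. The forms $E_8$ and $H_+^{\oplus4}$ are even and unimodular, of the same rank and determinant. Hence they are isometric over $\ZZ_q$ for every prime $q$. By Proposition \ref{prop:lift}, the class
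\[\phi(V)-\phi(V_0)=8\phi(V_1)=2^{k+3}\sigma(\eta)\]
lifts to $\Xi$. Since $p$ is odd, so does $\sigma(\eta)$.

Quillen's Brauer lift $BGL(\overline\FF_2)\to BU$ is an $\FF_p$-homology isomorphism, and on each $BGL_n(\FF_{2^r})$ it is given by a virtual representation \cite{Qu}. By compactness, $\sigma\colon BU^\wedge_p\to\Lambda$ therefore lifts to $\Xi$. The homotopy groups of $\Lambda$ lie in the degrees $4i+2$. So the composite of $\sigma$ with the complexification $\Lambda\to BU^\wedge_p$ is a weak equivalence, and we obtain the section.
\end{proof}

The second choice is based on an ideal class. We write $Q=\Omega^\infty\Sigma^\infty$.

\begin{prop}\label{prop:class}
Let $p$ be irregular, and let $u=e_{S^m}$ with $m$ even. There is a map
\[\lambda\colon Q(BC_p)\longrightarrow\Omega^6_0(G/\Top(6))\]
with the following property. For infinitely many $n$, there is an element $x_n\in\pi_n(Q(BC_p);\ZZ/p)$ such that $\epsilon_u\lambda(x_n)\in K_n(\ZZ;\ZZ/p)$ is not in the image of $\pi_n(\mathbb S;\ZZ/p)$.
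\end{prop}
\begin{proof}
Let $\cO=\ZZ[\zeta_p]$, and let $\omega$ be the mod $p$ cyclotomic character. By Kummer's criterion, there is an ideal $\fa$ whose class in $\mathrm{Cl}(\cO)/p$ is non-zero and lies in the $\omega^a$-eigenspace for some odd $a$. By Rim's theorem, there is a projective $\ZZ C_p$-module $J$ of rank one with $J\otimes_{\ZZ C_p}\cO\cong\fa$. It becomes free over $\widehat\ZZ C_p$. So the hyperbolic lattice $V=J\oplus J^*$ and the lattice $V_0=\ZZ[C_p]\otimes H$ become isometric over $\widehat\ZZ$. Let
\[\theta\colon\Sigma^\infty_+BC_p\longrightarrow K(\ZZ)\]
be the map of spectra given by $2([V]-[V_0])$.

By the Barratt--Priddy--Quillen--Segal theorem, $B(C_p\wr\Sigma_\infty)\to Q_0(BC_{p+})$ is a homology isomorphism. The restriction of $\Omega^\infty\theta$ to $B(C_p\wr\Sigma_r)$ is $\phi(V^{\oplus r})-\phi(V_0^{\oplus r})$. This lifts to $\Xi$ by Proposition \ref{prop:lift}, applied with $S=C_p\times\{1,\dots,r\}$. By compactness, $\Omega^\infty\theta$ lifts to a map $Q_0(BC_{p+})\to\Xi$. We restrict it to $Q(BC_p)$. By Theorem \ref{thm:MM}(ii), the restriction comes from a map $\lambda$ to $\Omega^6_0(G/\Top(6))$. On mod $p$ homotopy groups, $\epsilon_u\lambda$ agrees with $\theta$.

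We compute $\theta$ on powers of the Bott element $\beta\in\pi_2(\Sigma_+^\infty BC_p;\ZZ/p)$; compare \cite[Section 2]{FGV}. We also write $\beta$ for its image in $K_2(\cO;\ZZ/p)$. The lattices $J$, $J^*$ and $\ZZ C_p$ are extensions of $\fa$, $\bar\fa^{-1}$ and $\cO$, respectively, by the trivial module $\ZZ$. Since $a$ is odd, $\fa$ and $\bar\fa^{-1}$ have the same class in $\mathrm{Cl}(\cO)/p$. By additivity,
\[\theta(\beta^i)=4\tr(z_i),\qquad z_i=\beta^i\cdot([\fa]-1)\in K_{2i}(\cO;\ZZ/p),\]
where $\tr$ is the transfer from $\cO$ to $\ZZ$.

Let $i>0$ with $i\equiv-a \pmod{p-1}$. Then $z_i$ is Galois invariant, so the image of $\tr(z_i)$ in $K_{2i}(\cO[\frac1p];\ZZ/p)$ is $(p-1)z_i$. This remains non-zero after $K(1)$-localization. Indeed, $\beta$ becomes invertible, and in Thomason's descent spectral sequence \cite{Th}, which collapses here, $[\fa]-1$ is detected by its non-zero class in $\mathrm{Cl}(\cO)/p\subset H^2_{\mathrm{\acute et}}(\cO[\frac1p];\mu_p)$.

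On the other hand, $\pi_n(L_{K(1)}\mathbb S;\ZZ/p)=0$ unless $n\equiv0$ or $-1$ modulo $2p-2$. As $i$ is odd, $\theta(\beta^i)$ does not come from $\pi_{2i}(\mathbb S;\ZZ/p)$. Finally, $\theta$ vanishes on the summand $\mathbb S$ of $\Sigma_+^\infty BC_p$. So we may take $x_{2i}$ to be the component of $\beta^i$ in the other summand.
\end{proof}

\subsection{\normalfont\textit{Inserting the disc bundles}}\label{sub:implant}
For a compact smooth manifold $N$, let $\cA(N)$ be the monoid of bundle maps $TN\to TN$ which cover a homotopy equivalence and are the identity near $\partial N$. Let $\cA^t(N)$ be its analogue for the tangent microbundle. Taking derivatives defines the homotopy quotients
\[\cF(N)=\cA(N)/\Diff_\partial(N),\qquad\cF^t(N)=\cA^t(N)/\Homeo_\partial(N),\]
and a map $\cF(N)\to\cF^t(N)$. There is a homotopy fiber sequence
\begin{equation}\label{eq:F}
\cA(N)\to\cF(N)\to B\Diff_\partial(N)\to B\cA(N).
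\end{equation}
The space $\cA(N)$ is null. Indeed, it is a union of components of a space of sections over $N$, relative to $\partial N$, whose fiber is the frame bundle of $N$.

For $a\geq6$, the Alexander trick and smoothing theory \cite[Essay V]{KS} identify the base components of $\cF(D^a)$, $\cF^t(D^a)$ and $\cA^t(D^a)\simeq\Omega^a\Top(a)$. Suppose that $N$ and $P$ are closed and that $D^a\times P\subset N$ is an embedding of codimension $0$. Taking the product with $P$ and extending by the identity, we obtain
\begin{equation}\label{eq:insert}
\Omega_0^{a+1}(G/\Top(a))\longrightarrow\cF(D^a)\longrightarrow\cF(N).
\end{equation}

\begin{lem}\label{lem:detect}
Let $Y=\Sigma Y'$ with $Y'$ connected. Let $y_0,y_1\colon Y\to\Omega^a(G/\Top(a))$ be maps whose adjoints have the same image in $[Y',\cF(N)]$. Let $u=e$, or let $u=\Delta$ and $N$ be oriented. Then there is a stable cohomotopy class $w\in\widetilde\pi^0(Y\wedge N_+)$ such that, up to phantom maps,
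\[\epsilon_{u_P}(y_1)-\epsilon_{u_P}(y_0)=\textstyle\int_Nw\cdot u(TN)\in\widetilde R^0(Y).\]
\end{lem}
\begin{proof}
Put $y=y_1-y_0$. It gives an $\RR^a$-bundle $\xi_y$ over $Y\times D^a$ which is trivialized over $Y\times\partial D^a$. Let $\tau_y$ be the bundle over $Y\times N$ which is $\xi_y\oplus TP$ over $Y\times D^a\times P$ and $TN$ elsewhere. The map $y$ also provides a stable fiber homotopy equivalence $t_y$ from $\tau_y$ to $TN$. By the definitions,
\[t_{y*}u(\tau_y)=u(TN)+z,\qquad \textstyle\int_Nz=\pm\epsilon_{u_P}(y),\]
where $z$ is supported on $D^a\times P$ and vanishes over the base point of $Y$.

The adjoints of $y_0$ and $y_1$ have the same image in $[Y',\cF^t(N)]$. So the image of $y$ in $[Y',\cA^t(N)]$ comes from a map $Y'\to\Homeo(N)$. Clutching with this map gives a topological $N$-bundle $E\to Y$, together with a fiber homotopy equivalence $E\to Y\times N$ which is covered by a bundle map $\tau\to\tau_y$.

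Lemma \ref{lem:spivak} now yields a second equivalence $t$ from $\tau_y$ to $TN$. It differs from $t_y$ by a unit $1+w'$ with $w'\in\widetilde\pi^0(Y\wedge N_+)$. Since $Y$ is a suspension, $w'z=0$. Therefore
\[\textstyle\int_Eu=\int_N(1+w')(u(TN)+z)=\int_{Y\times N}u+\int_Nw'\cdot u(TN)\pm\epsilon_{u_P}(y).\]
By the index theorems, $\int_Eu=\int_{Y\times N}u$ up to phantom maps. So the claim holds with $w=\mp w'$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:L}.}
Let $N$ be $M$ if $M$ is closed, and the double of $M$ otherwise. Take $a=d$, let $P$ be a point, and choose $D^d$ in the interior of $M$. Let $Y'=\Sigma^jBC_p$ and $Y=\Sigma Y'$. Since $j+d+1$ is even,
\[\widetilde{KO}[\tfrac12]^{-d}(Y)\cong\ZZ_p^{(p-1)/2},\]
and this group contains no phantom classes. Loop the section of Proposition \ref{prop:signature} $d-6$ times and apply Theorem \ref{thm:MM}(ii). This shows that every element $x$ of the group is $\epsilon_\Delta(y_x)$ for some map
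\[y_x\colon Y\to\Omega^d(G/\Top(6))\to\Omega^d(G/\Top(d)).\]
By \eqref{eq:insert}, $y_x$ gives a $D^d$-bundle over $Y'$, and hence an element of $[Y',B\Diff_\partial(M)]$.

Suppose that $x_0$ and $x_1$ give the same element. Then they give the same element of $[Y',B\Diff(N)]$. Since $\cA(N)$ is null, \eqref{eq:F} shows that they give the same element of $[Y',\cF(N)]$. By Lemma \ref{lem:detect}, $x_1-x_0$ is in the image of a homomorphism from $\widetilde\pi^0(Y\wedge N_+)$.

This last group is finite. Indeed, $\widetilde\pi^{-k}(BC_p)$ is finite for all $k\geq1$ by the Segal conjecture \cite{Ca}, and we may induct over the cells of $N$. So $x_1-x_0$ is torsion, and hence zero.

We have found uncountably many pointed classes. As $\pi_0\Diff_\partial(M)$ is countable, they represent uncountably many bundles. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:K}.}
Let $Z=BC(M)$ in case (i), and $Z=B\Diff_\partial(M)$ in case (ii). We must show that no iterated loop space of $Z$ is null.

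We first choose a closed manifold $N$ and an embedding $D^6\times S^m\subset N$ of codimension $0$, with $m$ even, such that $B\Diff_\partial(D^6)\to B\Diff(N)$ factors through $Z$. In case (ii), take $m=d-6$, embed $D^6\times S^m$ in a chart of $M$, and let $N$ be $M$ or its double.

In case (i), choose an embedding $D^6\times D^{d-5}\subset M\times I$ which meets the boundary exactly in $D^6\times\partial D^{d-5}$, and does so in the interior of $M\times\{1\}$. Taking the product with $D^{d-5}$ and extending by the identity defines $\Diff_\partial(D^6)\to C(M)$. Choose $r\in\{1,2\}$ such that $m=d+r-6$ is even, and put $N=\partial(M\times I\times D^r)$, with corners rounded. Concordances act on $N$. The resulting action of $\Diff_\partial(D^6)$ is the one on $D^6\times\partial(D^{d-5}\times D^r)=D^6\times S^m$, extended by the identity.

Now suppose that $\Omega^kZ$ is null for some $k\geq1$. Let $\lambda$ be as in Proposition \ref{prop:class}, and put $B=\Omega_0^{k+1}Q(BC_p)$. Looping $\lambda$ and \eqref{eq:insert} gives
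\[B\longrightarrow\Omega^k\cF(D^6)\longrightarrow\Omega^k\cF(N).\]
The further composite to $\Omega^kB\Diff(N)$ factors through $\Omega^kZ$, so it is nullhomotopic by Lemma \ref{lem:torsion}. By \eqref{eq:F}, our map therefore lifts to $\Omega^k\cA(N)$. By Lemma \ref{lem:torsion} again, it is nullhomotopic.

For large $n$, it follows that the adjoint of $y=\lambda(x_n)$ has trivial image in $\cF(N)$. Apply Lemma \ref{lem:detect} to the Moore space $Y=S^{n-1}\cup_pe^n$. It gives
\[\epsilon_{e_{S^m}}(y)=\textstyle\int_Nw\cdot e(TN)\in K_n(\ZZ;\ZZ/p).\]
As $N$ is smooth, $e(TN)$ lifts to the sphere spectrum. So the right-hand side comes from $\pi_n(\mathbb S;\ZZ/p)$, which contradicts Proposition \ref{prop:class}. \qed

\medskip

\noindent\textbf{Proof of Corollary \ref{cor:main}.}
Let $p$ be irregular. By Theorems \ref{thm:K} and \ref{thm:L}, the identity component of $\Omega^kX$ is not null for any $k\geq0$. Part (i) follows from Theorem \ref{thm:MM}(i).

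Suppose that $X\to T_\infty X$ were an isomorphism on mod $p$ homotopy groups in all large degrees. Then the homotopy groups of its homotopy fiber would be uniquely $p$-divisible in large degrees, so some iterated loop space of that fiber would be null. By Lemma \ref{lem:null}, some iterated loop space of $X$ would then be null as well. This proves (ii). \qed

\end{document}
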